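\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Q{{\mathbb Q}}
\newcommand\C{{\mathbb C}}
\newcommand\PP{{\mathbb P}}
\newcommand\Gm{{\mathbb G}_m}
\newcommand\cO{{\mathcal O}}
\newcommand\cG{{\mathcal G}}
\newcommand\cA{{\mathcal A}}
\newcommand\m{{\mathfrak m}}
\newcommand\n{{\mathfrak n}}
\newcommand\p{{\mathfrak p}}
\newcommand\Trop{\operatorname{Trop}}
\newcommand\ord{\operatorname{ord}}
\newcommand\spn{\operatorname{span}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\title{Resolution of singularities in polynomial degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
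\maketitle

\begin{abstract}
Singularities can be resolved in characteristic zero, but the known general estimate for the size of a resolution climbs one level of the Grzegorczyk hierarchy with each dimension. This leaves open whether there is an elementary bound, and whether the size is polynomial in the degree when the dimension is fixed. We answer both questions positively. A hypersurface of degree $\delta$ in $\PP^n$ has a log resolution given by one blow-up, along forms of degree at most $\delta^{n^{O(1)}4^n}$. For fixed $n$, these forms can be computed over $\Q$ in polynomial time. The degree bound also holds in every characteristic $p>\delta^{4^n}$. The resolution is allowed to modify smooth points. The method resembles an idea used for non-SOS Positivstellens\"atze: add redundant polynomials to the input, and then use only monomials in the enlarged list. We show that derivatives and iterated discriminants are enough. The same list also writes every non-negative real polynomial as a quotient of sums of monomial squares.
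\end{abstract}

\section{Introduction}

We use the term \emph{log resolution} of forms $g_1,\dots,g_s\in k[x_0,\dots,x_n]$ for a projective birational morphism $\pi:Y\to\PP^n$ with three properties: $Y$ is smooth, the ideal $(g_1,\dots,g_s)$ becomes invertible on $Y$, and one simple normal crossings (SNC) divisor contains the exceptional locus and the preimages of all the hypersurfaces $g_i=0$. A \emph{resolution} of a variety is a projective birational morphism onto it from a smooth variety. In characteristic zero both exist by Hironaka's theorem~\cite{Hir}. They underlie the study of multiplier ideals, local zeta functions and mixed Hodge structures. Any quantitative use of them depends on how large $Y$ has to be.

In this article we show that $Y$ can be chosen with degree polynomial in the degrees of the $g_i$ and doubly exponential in $n$ (Theorem~\ref{thm:main}). For fixed $n$ it can be found in polynomial time (Theorem~\ref{thm:alg}). We first describe what was known.

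For plane curves, polynomial bounds go back to Teitelbaum~\cite{Teit}. In arbitrary dimension, the best estimate that we know of is due to Bierstone, Grigoriev, Milman and W{\l}odarczyk~\cite{BGMW}. They bound the complexity of Hironaka's algorithm by a function in the Grzegorczyk class $\mathcal E^{n+3}$, and deduce resolution in characteristic larger than a function of this kind. For comparison, every tower of exponentials of fixed height lies in $\mathcal E^3$. The growth comes from the nested recursion of the algorithm: degrees increase with each blow-up, and the number of later blow-ups is estimated from those degrees.

There are other constructions. The weighted blow-ups of~\cite{ATW} simplify the algorithm. Bogomolov and Pantev~\cite{BP}, and Abramovich and de Jong~\cite{AdJ}, obtain resolutions in the above sense from fibrations by curves, Galois covers and toroidal geometry. We are not aware of elementary degree bounds for these methods. Binyamini and Novikov~\cite{BN} obtain polynomial bounds in fixed dimension for complex cellular covers. These replace resolution in several applications, but they are collections of analytic charts and do not form a birational model.

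Our method has a parallel in polynomial optimization. Roebers, Vera and Zuluaga~\cite{RVZ} certify positivity using only \emph{sums of monomial squares} (SOMS). This class is far too small when evaluated at the variables. It becomes sufficient when evaluated at a list that includes suitable redundant polynomials, and the constraints are then handled by univariate constructions. The birational analogue of a SOMS is the blow-up of an ideal generated by monomials. Such blow-ups are governed by lattice geometry, so their size can be estimated directly. In singularity theory, resolving by a toric map after adding coordinates is an older proposal of Teissier~\cite{Teis}, but its known general solution starts from Hironaka's theorem (Section~\ref{sec:about}). We therefore look for a short, explicit list of redundant polynomials whose monomials resolve the input.

\subsection{Results Summary}

Dehomogenize the $g_i$. Adjoin $x_n$ and all derivatives with respect to $x_n$. Take the discriminant of the squarefree part of the product of these polynomials, times its leading coefficient. Repeat with this one polynomial and the variable $x_{n-1}$, and so on. Call the resulting list $f=(f_1,\dots,f_N)$. We prove that the closure of the graph of a map
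\begin{equation}\label{eq:form}
x\longmapsto\big(f(x)^{a_0}:\dots:f(x)^{a_\ell}\big),\qquad a_0,\dots,a_\ell\in\Z^N,
\end{equation}
is a log resolution, for exponents $a_i$ that are polynomially bounded when $n$ is fixed.

The proof has two parts. The first shows that $f$ is \emph{sch\"on}, meaning that all toric degenerations of its image are smooth (Theorem~\ref{thm:schon}). The discriminant reduces this to a statement in one variable, as in Jung's method~\cite{Jung}. The derivatives settle that statement (Lemma~\ref{lem:thom}). Nothing is blown up during this induction, so degrees grow only as they do under elimination. The second part chooses the exponents. It requires a unimodular subdivision of a fan, together with a strictly convex function, both of polynomial size (Lemma~\ref{lem:subdiv}). Neither part uses Hironaka's theorem.

It follows that a projective variety of dimension $m$ and degree $\delta$ has a resolution of degree $\delta^{2^{O(m)}}$ (Corollary~\ref{cor:variety}). In the setting of~\cite{RVZ}, we also obtain a SOMS form of Artin's theorem (Proposition~\ref{prop:soms}).

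\subsection{Organization}

Section~\ref{sec:prelim} fixes notation and states the classical results that we use. Section~\ref{sec:about} reviews earlier monomial resolutions and shows why shorter lists fail. Section~\ref{sec:results} states the main results and illustrates them. Their proofs are in Section~\ref{sec:proofs}, which also treats real polynomials. Section~\ref{sec:end} lists some remaining questions.

\section{Preliminaries}\label{sec:prelim}

A \emph{list} is a tuple $f=(f_1,\dots,f_N)$ of nonzero polynomials in $k[x]=k[x_1,\dots,x_n]$ in which every $x_i$ occurs. Put
\[
U_f=\{x\in\mathbb A^n: f_1(x)\cdots f_N(x)\ne0\}.
\]
The map $f$ embeds $U_f$ as a closed subvariety of the torus $T=\Gm^N$. For $a\in\Z^N$, write $f^a=\prod_l f_l^{a_l}$. A fan $\Sigma$ in $\R^N$ defines a toric variety $X_\Sigma\supseteq T$, with affine charts $X_\sigma$ and orbits $T_\sigma$ for $\sigma\in\Sigma$. The fan is \emph{unimodular} if each cone is generated by part of a basis of $\Z^N$.

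For the rest of this section, $k$ is algebraically closed. The tropical variety $\Trop(f)\subseteq\R^N$ consists of the vectors $(\operatorname{val}f_l(z))_l$, where $z$ is a point of $U_f$ over a field extension with a real valuation trivial on $k$.

\begin{theorem}[{\cite[Ch.~3]{MS}, \cite[Prop.~2.3]{Tev}}]\label{thm:trop}
$\Trop(f)$ is the support of a rational fan of pure dimension $n$ that is balanced with positive weights. Its rational points are attained over any algebraically closed extension with value group $\Q$. If the support of $\Sigma$ contains $\Trop(f)$, then the closure of $U_f$ in $X_\Sigma$ is complete.
\end{theorem}

\begin{theorem}[Perron, B\'ezout; see \cite{Plo}]\label{thm:perron}
Any $n+1$ polynomials in $k[x]$ of degree at most $\Delta$ satisfy a nonzero polynomial relation of degree at most $\Delta^n$ in each variable. If $n$ of them are algebraically independent, then $k(x)$ has degree at most $\Delta^n$ over the field they generate.
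\end{theorem}

\begin{theorem}[Abhyankar's lemma {\cite[Exp.~XIII, \S5]{SGA}}]\label{thm:abh}
Let $P$ be a monic polynomial of degree $q$ over $k[[\epsilon,\tau_1,\dots,\tau_r]][1/\epsilon]$ whose discriminant is a unit. If $q!\neq0$ in $k$, then $P$ splits into linear factors over $k[[\epsilon^{1/q!},\tau_1,\dots,\tau_r]][1/\epsilon]$.
\end{theorem}

Let $\cO=k[[\epsilon]]$ and $K=k((\epsilon))$. An \emph{arc} is a point $z\in U_f(K)$. We rescale each member of the list by its value on the arc, and set
\[
A_z=\cO\big[f_1/f_1(z),\dots,f_N/f_N(z)\big]\subseteq K[x],\qquad
\m_z=\{a\in A_z: a(z)\in\epsilon\cO\}.
\]
Let $R_z$ be the localization of $A_z$ at the maximal ideal $\m_z$.

\begin{definition}[Sch\"on list]\label{def:schon}
The list $f$ is sch\"on if, for every arc $z$, the maximal ideal of $R_z$ is generated by $\epsilon$ and $n$ further elements. A list over an arbitrary field is sch\"on if it is so over the algebraic closure.
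\end{definition}

The term is Tevelev's~\cite{Tev}. Definition~\ref{def:schon} restates the criterion of~\cite{HK} that all initial degenerations be smooth, and it is the only form that we use.

\begin{remark}\label{rem:basic}
We have $A_z[1/\epsilon]=K[x]$, so the kernel of evaluation at $z$ is a prime of height $n$ strictly inside $\m_z$. For a sch\"on list, $R_z$ is therefore regular of dimension $n+1$, and its completion is $\widehat R_z=\cO[[\tau_1,\dots,\tau_n]]$. We may choose the $\tau_i$ to vanish at $z$.

If $\cO$ is replaced by a finite extension $\cO_1=k[[\epsilon_1]]$, flatness shows that $A_z$ is replaced by $A_z\otimes_\cO\cO_1$. Its quotient by the uniformizer does not change. Hence the condition at $z$ may be checked after any such extension.
\end{remark}

\section{About monomial resolutions}\label{sec:about}

A polynomial that is nondegenerate for its Newton polyhedron is resolved by monomials in the variables~\cite{Kho}. Teissier~\cite{Teis} proposed reaching a similar situation by adding coordinates, and Gonz\'alez P\'erez~\cite{GP} did so for quasi-ordinary hypersurface germs. In characteristic zero, Luxton and Qu~\cite{LQ} proved that every variety has a sch\"on open subset, and Tevelev~\cite{Tev2} showed that embedded resolutions are induced by toric maps after a re-embedding. Both of these general results read the new coordinates off a resolution that is already given. They cannot, therefore, improve the bounds for it.

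The next two examples show that neither discriminants nor derivatives in the last variable suffice alone.

\begin{example}[The discriminant alone fails]\label{ex:one}
Let $g=(y-1)^2-x^3$, whose discriminant in $y$ is $4x^3$. Take $f=(x,y,g)$ and $z=(\epsilon,1+\epsilon)$. Then $A_z$ is generated by $a=x/\epsilon$, $b=y-1$ and $c=g/\epsilon^2$, with the single relation $b^2=\epsilon^2c+\epsilon^3a^3$. Modulo $\epsilon$ this reads $b^2=0$, so $f$ is not sch\"on.
\end{example}

\begin{example}[Derivatives in the last variable alone fail]\label{ex:two}
Let $g=y^2-(x-1)^3$. Take $f=(x,y,g,2y,2)$ and $z=(1+\epsilon,\epsilon)$. Then $A_z$ is generated by $a=x-1$, $b=y/\epsilon$ and $c=g/\epsilon^2$, with the single relation $a^3=\epsilon^2(b^2-c)$. Again $f$ is not sch\"on.
\end{example}

\section{Monomial resolutions of polynomial degree}\label{sec:results}

Throughout, $\delta\ge2$ is an integer, and
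\[
\Delta:=\delta^{4^n},\qquad \operatorname{char}k=0\quad\text{or}\quad\operatorname{char}k>\Delta .
\]
The input consists of nonconstant forms $g_1,\dots,g_s\in k[x_0,\dots,x_n]$ whose degrees sum to at most $\delta$. We keep the same names after setting $x_0=1$.

\subsection{An explicit sch\"on list}

\begin{definition}[Completed list]\label{def:list}
Let $\cG_n$ consist of the nonzero derivatives, of all orders $\geq0$, of $x_n,g_1,\dots,g_s$ with respect to $x_n$. Given $\cG_j\subseteq k[x_1,\dots,x_j]$, let $P_j$ be the squarefree part of the product of its members, and put
\[
\rho_{j-1}=\operatorname{Res}_{x_j}\big(P_j,\partial P_j/\partial x_j\big).
\]
For $j\ge2$, let $\cG_{j-1}$ consist of the nonzero derivatives, of all orders $\ge0$, of $x_{j-1}$ and $\rho_{j-1}$ with respect to $x_{j-1}$. The completed list is the concatenation of $\cG_1,\dots,\cG_n$.
\end{definition}

This is a variant of the stratifying families of real algebraic geometry~\cite[\S9.1]{BCR}.

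Put $\delta_j=\delta^{4^{n-j}}$. By descending induction, $\cG_j$ has at most $3\delta_j$ members, each of degree at most $\delta_j$, and
\[
\deg P_j\le1+\tfrac12\delta_j(\delta_j+1)\le\delta_j^2,\qquad \deg\rho_{j-1}\le\delta_j^4.
\]
The assumption on the characteristic makes $P_j$ separable in $x_j$, so $\rho_{j-1}\ne0$. In particular, $\Delta$ bounds the length $N$ of the list, the degrees of its members, and the degrees of the $P_j$.

Our first main result is proved in Section~\ref{sec:pfschon}.

\begin{theorem}[Explicit sch\"on list]\label{thm:schon}
The completed list is sch\"on.
\end{theorem}

\subsection{Degree and complexity bounds}

The next two theorems are proved in Sections~\ref{sec:pfmain} and~\ref{sec:pfalg}.

\begin{theorem}[Log resolution in polynomial degree]\label{thm:main}
There is an absolute constant $c$ with the following property. Let $n\ge2$, and let $f$ be the completed list of $g_1,\dots,g_s$. There are forms $h_0,\dots,h_\ell\in k[x_0,\dots,x_n]$ of a common degree
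\[
D\le\delta^{\,n^c4^n},
\]
each equal to a monomial in $f$ when $x_0=1$, such that the blow-up $\pi:Y\to\PP^n$ of $(h_0,\dots,h_\ell)$ satisfies:
\begin{enumerate}[label=(\roman*)]
\item $Y$ is smooth, and $(h_0:\dots:h_\ell)$ embeds it in $\PP^\ell$;
\item $\pi$ is an isomorphism over $U_f$, and $Y\setminus\pi^{-1}(U_f)$ is an SNC divisor;
\item the ideal $(g_1,\dots,g_s)$ becomes invertible on $Y$.
\end{enumerate}
In particular, $\pi$ is a log resolution of $g_1,\dots,g_s$.
\end{theorem}

\begin{theorem}[Polynomial time]\label{thm:alg}
Fix $n\ge2$ and let $k=\Q$. The forms $h_0,\dots,h_\ell$ can be computed in time polynomial in $\delta$ and the bit size of the input.
\end{theorem}

\begin{corollary}[Resolution of varieties]\label{cor:variety}
Let $k$ be algebraically closed.
\begin{enumerate}[label=(\roman*)]
\item In Theorem~\ref{thm:main}, $\deg Y\le D^n$. If $\pi^*\operatorname{div}(g_1\cdots g_s)=\sum_i m_iE_i$ with $E_i$ prime, then $\sum_i m_i\deg E_i\le\delta D^{n-1}$.
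\item Every irreducible projective variety $X$ of dimension $n-1\ge1$ and degree $\delta$ has a resolution $\widetilde X\to X$ such that $\widetilde X$ has a projective embedding of degree at most $\delta^{\,n^{c+1}4^n}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $L$ and $L'$ be the hyperplane classes on $Y$ coming from $\PP^n$ and $\PP^\ell$. Both are nef, and $DL-L'$ is effective. Hence $L^i\cdot (L')^{n-i}\le D^{n-i}$ for all $i$, which gives~(i).

For (ii), a general linear projection maps $X$ finitely and birationally onto a hypersurface $X'\subseteq\PP^n$ of degree $\delta$. Apply Theorem~\ref{thm:main} to its equation. Since $\PP^n$ is normal, $\pi$ is an isomorphism over the generic point of $X'$. The strict transform $\widetilde X$ of $X'$ is a component of an SNC divisor, so it is smooth. The morphism $\widetilde X\to X'$ factors through the normalization of $X'$, and thus through $X$. Part (i) bounds the degree of $\widetilde X$.
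\end{proof}

\begin{remark}[What is not claimed]\label{rem:weak}
The algorithm analyzed in~\cite{BGMW} is canonical, uses smooth centers and leaves the regular locus unchanged. We claim none of these properties: $\pi$ may modify smooth points on the added hypersurfaces. Our results bound the size of a resolution. They do not bound the running time of Hironaka's algorithm.
\end{remark}

\subsection{Illustrative Examples}

\begin{example}[Example~\ref{ex:one} revisited]
Adding $\partial g/\partial y=2(y-1)$ to the list adds the generator $b_1=(y-1)/\epsilon$ to $A_z$. Then $b=\epsilon b_1$ and $c=b_1^2-\epsilon a^3$. So $A_z$ becomes the polynomial ring $\cO[a,b_1]$.
\end{example}

\begin{example}[Example~\ref{ex:two} revisited]
Here $P_2=y(y^2-(x-1)^3)$, and $\rho_1$ is a constant times $(x-1)^9$. Its eighth derivative puts a multiple of $x-1$ in the completed list. Up to constants, the other members are $1,x,y,g$ and powers of $x-1$. Hence $A_z=\cO[(x-1)/\epsilon,\,y/\epsilon]$ is a polynomial ring.
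\end{example}

\section{Delayed proofs and the case of real polynomials}\label{sec:proofs}

The completed list and its monomials are defined over $k$. The conclusions of Theorems~\ref{thm:schon} and~\ref{thm:main} can be checked after extending scalars. So in Sections~\ref{sec:pfschon} and~\ref{sec:pfmain} we take $k$ algebraically closed.

\subsection{Proof that the completed list is sch\"on (Theorem~\ref{thm:schon})}\label{sec:pfschon}

We begin with one variable. The lemma below is a ring-theoretic relative of Thom's lemma~\cite[\S2.5]{BCR}. Induction along derivatives over valued fields goes back to Cohen~\cite{Coh}.

Let $R=\cO[[\tau_1,\dots,\tau_r]]$, with maximal ideal $\n$, and let $S=R[1/\epsilon]$. Since $\epsilon$ is prime in $R$, every unit of $S$ is a power of $\epsilon$ times a unit of $R$.

\begin{lemma}\label{lem:thom}
Let $\cG\subseteq S[t]$ be a finite set of polynomials of degree at most $\Delta$, not all constant. Suppose that $\cG$ contains the derivative of each nonconstant member, and that $u(0)$ is a unit of $S$ for all $u\in\cG$. Put
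\[
A=R\big[u/u(0):u\in\cG\big],\qquad \m=\{a\in A:a(0)\in\n\}.
\]
Then $A_\m=R[\theta]_{(\n,\theta)}$, where $\theta=\epsilon^{e}t$ for some $e\in\Z$.
\end{lemma}

\begin{proof}
We show by induction on the degree that each nonconstant $u\in\cG$ has an exponent $e(u)$ for which $\theta_u=\epsilon^{e(u)}t$ satisfies
\begin{equation}\label{eq:claim}
u/u(0)\in1+\theta_uR[\theta_u],\qquad \theta_u\in\m A_\m .
\end{equation}
Write $u'(0)/u(0)=\omega\epsilon^{b}$ with $\omega\in R^\times$. If $\deg u=1$, then $u/u(0)-1=\omega\epsilon^bt$, and $e(u)=b$ works.

Otherwise, the induction hypothesis gives $u'/u'(0)=1+\sum_{i\ge1}c_i\theta_{u'}^i$ with $c_i\in R$. Integrating,
\[
\frac{u}{u(0)}-1=\omega\epsilon^bt\,\Big(1+\sum_{i\ge1}\frac{c_i}{i+1}\theta_{u'}^i\Big).
\]
The denominators are at most $\Delta$, so they are invertible. The left side lies in $\m$. The factor in parentheses is a unit of $A_\m$, because $\theta_{u'}\in\m A_\m$. Hence $\epsilon^bt\in\m A_\m$, and \eqref{eq:claim} holds with $e(u)=\min\{b,e(u')\}$.

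Let $e$ be the least of the $e(u)$. By~\eqref{eq:claim}, $A\subseteq R[\theta]\subseteq A_\m$. So $A_\m$ is the localization of $R[\theta]$ at the prime $\m A_\m\cap R[\theta]$. This prime contains the maximal ideal $(\n,\theta)$, and therefore equals it.
\end{proof}

To apply the lemma we need an origin for $t$ at which all members of the list are units. The discriminant provides one.

\begin{proof}[Proof of Theorem~\ref{thm:schon}]
We show by induction on $j$ that $(\cG_1,\dots,\cG_j)$ is a sch\"on list in $j$ variables. For $j=0$ we have $R_z=\cO$. Let $j\ge1$, write $t=x_j$, and let $z=(z',\zeta)$ be an arc. By induction and Remark~\ref{rem:basic},
\[
R:=\widehat R_{z'}=\cO[[\tau_1,\dots,\tau_{j-1}]],\qquad \tau_i(z')=0.
\]
Let $\p=(\tau_1,\dots,\tau_{j-1})R$ and $S=R[1/\epsilon]\supseteq K[x_1,\dots,x_{j-1}]$. Setting $\tau=0$ extends evaluation at $z'$ to $S$. Every unit $b$ of $S$ satisfies
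\begin{equation}\label{eq:unit}
b\in b(z')(1+\p).
\end{equation}

The resultant $\rho_{j-1}$ is a member of $\cG_{j-1}$, or a nonzero constant if $j=1$. So it is a unit of $S$, and the same is true of the leading coefficient and the discriminant of $P_j$. By Theorem~\ref{thm:abh} and Remark~\ref{rem:basic}, we may replace $\epsilon$ by a root and assume that all roots $r_1,\dots,r_q$ of $P_j$ lie in $S$. Their differences are units.

The elements $\zeta-r_i(z')$ are nonzero because $P_j(z)\ne0$. Number the roots so that $\zeta-r_1(z')$ has the largest order in $\epsilon$, and put
\[
\xi=\zeta+r_1-r_1(z')\in S.
\]
For $i\ne1$, \eqref{eq:unit} gives
\[
\xi-r_i\in\big(\zeta-r_i(z')\big)+(r_1-r_i)(z')\,\p .
\]
By the choice of $r_1$, we have $\ord\,(r_1-r_i)(z')\ge\ord(\zeta-r_i(z'))$. Thus $\xi-r_i\in(\zeta-r_i(z'))(1+\p)$. This also holds for $i=1$.

Each $u\in\cG_j$ divides a power of $P_j$, so it is a unit of $S$ times a product of factors $t-r_i$. Consequently,
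\begin{equation}\label{eq:section}
u(\xi)\in u(z)(1+\p)\qquad\text{for all }u\in\cG_j .
\end{equation}
Lemma~\ref{lem:thom} therefore applies to $\cG_j$ in the variable $t-\xi$. By~\eqref{eq:section}, its ring is $A=R[u/u(z):u\in\cG_j]$, and $\m$ is generated by $\n$ and the elements $u/u(z)-1$.

Finally, $A_z\subseteq A_{z'}[1/\epsilon][t]$, and $R$ is flat over $A_{z'}$. So $R\otimes_{A_{z'}}A_z$ embeds in $S[t]$, and its image is $A$. Reducing modulo $\n$ and localizing gives
\[
R_z/\m_{z'}R_z\cong A_\m/\n A_\m=k[\theta]_{(\theta)} .
\]
Hence the maximal ideal of $R_z$ is generated by that of $R_{z'}$ and one more element.
\end{proof}

\subsection{Proof of the degree bound (Theorem~\ref{thm:main})}\label{sec:pfmain}

We first show that smoothness needs only a suitable fan. This is essentially a theorem of Luxton and Qu~\cite{LQ}. We include a proof from Definition~\ref{def:schon} that works in any characteristic.

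\begin{proposition}\label{prop:smooth}
Let $f$ be a sch\"on list. Let $\Sigma$ be a unimodular fan whose support contains $\Trop(f)$ and whose cones have dimension at most $n$. Then the closure $Y$ of $U_f$ in $X_\Sigma$ is complete and smooth, and $Y\setminus U_f$ is an SNC divisor.
\end{proposition}

\begin{proof}
$Y$ is complete by Theorem~\ref{thm:trop}. We claim that $\dim(Y\cap T_\sigma)\le n-\dim\sigma$. A component of positive dimension is affine and has complete closure. Its boundary is thus nonempty, has codimension one, and lies in orbits of larger cones. The claim follows by descending induction on $\dim\sigma$.

Let $y$ be a closed point of $Z=Y\cap T_\sigma$, and let $r=\dim\sigma$. Choose a basis $y_1,\dots,y_N$ of characters, rescaled by constants, so that $X_\sigma=\mathbb A^r\times\Gm^{N-r}$ and $y=(0,\dots,0,1,\dots,1)$. It suffices to extend $y_1,\dots,y_r$ to a regular system of parameters of $Y$ at $y$.

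Choose an arc $z$ with limit $y$, and put $\tilde y_i=y_i/y_i(z)$. The $\tilde y_i$ and the $f_l/f_l(z)$ are Laurent monomials in each other. So $R_z$ is a localization of $\cO[\tilde y_1,\dots,\tilde y_N]$, and $R_z/\epsilon R_z$ is the local ring of a smooth $n$-dimensional germ in $T$ at $(1,\dots,1)$. Modulo $\epsilon$ we have $y_i=0$ for $i\le r$ and $y_i=\tilde y_i$ for $i>r$. Hence this germ lies in $\Gm^r\times Z$, which has dimension at most $n$. It is therefore the germ of $\Gm^r\times Z_0$, where $Z_0$ is a reduced component of $Z$ that has dimension $n-r$ and is smooth at $y$.

Let $\eta=(\eta_1,\dots,\eta_{n-r})$ be general linear combinations of the $y_i-1$, $i>r$. They are a system of parameters of $Z$ at $y$ and local coordinates on $Z_0$. Put
\[
B=\widehat{\mathcal O}_{Y,y},\qquad B_0=k[[y_1,\dots,y_r,\eta]],\qquad
B_1=\widehat R_z=\cO[[\tilde y_1-1,\dots,\tilde y_r-1,\eta]].
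\]
Then $B_0$ is a power series subring of $B$. The ring $B$ is finite over $B_0$ and is generated over it by the $y_i$. As the completion of a local ring of a variety, $B$ is reduced and equidimensional, so it is torsion-free over $B_0$. Since $B_0$ is normal, we get $B=B_0$ as soon as $B$ has rank one.

Let $C$ be $B\otimes_{B_0}B_1$ modulo its $B_1$-torsion. It is a complete local ring, finite over $B_1$, and its rank is at least the rank of $B$ over $B_0$. The map $B\to C$ sends $y_1,\dots,y_r$ to units of $C[1/\epsilon]$. So it induces a $K$-algebra map $K[U_f]\to C[1/\epsilon]$. This sends every $\tilde y_i$ to an element of $C$ with residue $1$, and hence gives a local $\cO$-algebra map $B_1=\widehat R_z\to C$.

This last map agrees with the structure map $B_1\to C$ on $\tilde y_1,\dots,\tilde y_r$ and on $\eta$. So the two maps are equal. Thus the images of all $y_i\in B$ lie in the image of $B_1$, and $C$ is a quotient of $B_1$. It follows that $B$ has rank one.
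\end{proof}

It remains to find a small fan and a small projective embedding of its toric variety. From now on $f$ is the completed list. Call a number \emph{moderate} if its absolute value is at most $\Delta^{n^{O(1)}}$, with an absolute implied constant. A vector is moderate if its entries are.

Put $H=\Delta^n$. Let $\cA$ be the set of nonzero $a\in\Z^N$ with at most $n+1$ nonzero entries and $\|a\|_\infty\le H$. The cardinality of $\cA$ is moderate. The hyperplanes $a^\perp$, $a\in\cA$, cut $\R^N$ into a fan of pointed cones, which we call \emph{cells}.

\begin{lemma}\label{lem:fan}
$\Trop(f)$ is the support of a fan $\Sigma_0$ of cells, of pure dimension $n$. The primitive generators of its rays have entries bounded by the moderate number $V=n!\,((n+1)H^3)^n$.
\end{lemma}

\begin{proof}
Let $w\in\Trop(f)$, and choose any $n+1$ indices. In the relation given by Theorem~\ref{thm:perron}, two terms have the same valuation. So some $a\in\cA$ supported on these indices vanishes at $w$, and hence on the smallest cell containing $w$. That cell has dimension at most $n$, because any $n+1$ coordinates are dependent on it.

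Near a relative interior point of an $n$-dimensional cell, $\Trop(f)$ is therefore contained in that cell. By balancing, it has no boundary there. So it either contains the relative interior of the cell or misses it. Since $\Trop(f)$ has pure dimension $n$, the first claim follows.

Let $\sigma\in\Sigma_0$ be maximal. Choose a set $I$ of $n$ indices such that $w_I$ are coordinates on $\spn\sigma$. Take $w\in\sigma$ with $w_I$ linearly independent over $\Q$, and a point $z$ with $\operatorname{val}f(z)=w$. The $f_i(z)$, $i\in I$, are algebraically independent, and the field they generate has value group $\bigoplus_{i\in I}\Z w_i$. In particular $k(z)\cong k(x)$. By Theorem~\ref{thm:perron}, this group has index $e\le H$ in the value group of $k(z)$. Hence
\[
e\,w_l=\sum_{i\in I}c_{li}w_i,\qquad c_{li}\in\Z,\quad l=1,\dots,N.
\]
These identities hold on all of $\spn\sigma$, since it is a rational subspace and $w_I$ is independent over $\Q$. For $l\notin I$, comparison with the element of $\cA$ supported on $I\cup\{l\}$ found above gives $|c_{li}|\le H^2$. The same bound is clear for $l\in I$.

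In the coordinates $w_I$, each form $ea$ with $a\in\cA$ thus has integer coefficients bounded by $(n+1)H^3$. A ray of $\sigma$ spans the kernel of $n-1$ such forms. Cramer's rule gives a nonzero point of the ray with $w_I$ integral. Multiplying it by $e$ gives a point of $\Z^N$ with entries bounded by $V$.
\end{proof}

Star subdivisions are the classical way to make a fan unimodular~\cite{KKMS}. Short subdividing vectors for a single cone were obtained in~\cite{BvT,vT}. We need in addition a small strictly convex function. The choice of subdivision points below makes each step after the first $n$ cost only a factor depending on $n$.

\begin{lemma}\label{lem:subdiv}
$\Sigma_0$ has a unimodular subdivision $\Sigma$ whose primitive ray generators are moderate. Moreover, there is a function $\Phi$, linear on the cones of $\Sigma$ and with moderate integer values at these generators, that is strictly convex with respect to $\Sigma$ on each maximal cone of $\Sigma_0$.
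\end{lemma}

\begin{proof}
Each ray will carry a nonzero lattice point, its \emph{mark}, which need not be primitive. We start with the primitive generators. The \emph{index} of a simplicial cone $\tau$ with marks $v_1,\dots,v_r$ is the order of the group $G_\tau=(\Z^N\cap\spn\tau)/\sum_i\Z v_i$.

\smallskip\noindent\emph{The subdivision.}
A \emph{sweep} chooses a lattice point $v_\tau$ in the relative interior of each nonzero cone $\tau$ and then performs $n$ \emph{steps}, for $r=n,\dots,1$. Step $r$ star subdivides at all the $v_\tau$ with $\dim\tau=r$ and makes them marks. For $r=1$ only the marks change. In each step, every current maximal cone is subdivided at exactly one point. After the sweep, the maximal cones are spanned by $v_{\tau_1},\dots,v_{\tau_n}$, for the complete flags $\tau_1\subset\dots\subset\tau_n$ of the old fan.

In the first sweep, let $v_\tau$ be a sum of $\dim\tau$ linearly independent marks of $\tau$. The result is simplicial, and its indices are at most $\mu=n!\,(nV)^n$.

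In later sweeps, choose $v_\tau=\sum_i\lambda_iv_i$ with
\begin{equation}\label{eq:lambda}
\lambda_i\in\Big[\frac1{4n},\,1-\frac1{4n}\Big]\cup\{1\},
\end{equation}
and with some $\lambda_i\ne1$ if $G_\tau\neq0$. To see that this is possible, represent a uniformly random element of $G_\tau\ne0$ with coefficients in $(0,1]$. Each coefficient is uniform on a set $\{1/m,2/m,\dots,1\}$, so it violates~\eqref{eq:lambda} with probability less than $1/(2n)$. The element is zero with probability at most $1/2$. Hence some nonzero element satisfies~\eqref{eq:lambda}.

The cone of a flag has index $|G_{\tau_n}|\prod_r\lambda^{(r)}$, where $\lambda^{(r)}$ is the coefficient in $v_{\tau_r}$ of the mark outside $\tau_{r-1}$. Suppose that $G_{\tau_n}\ne0$, and take the least $r$ with $G_{\tau_r}\ne0$. If $\lambda^{(r)}$ were $1$, then $G_{\tau_{r-1}}=0$ would force all coefficients of $v_{\tau_r}$ to be $1$. So $\lambda^{(r)}\le1-1/(4n)$. Thus the fan is unimodular, with primitive marks, after a total of
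\[
J=n\big(1+\lceil4n\ln\mu\rceil\big)
\]
steps. Call this fan $\Sigma$.

All marks that ever occur have entries bounded by $W=n^JV$, which is moderate. Put $Q=n!\,W^n$. If $n$ marks lie in a maximal cone $\sigma_0\in\Sigma_0$, their determinant in the lattice $\Z^N\cap\spn\sigma_0$ is at most $Q$ in absolute value. So a primitive linear form on this lattice that vanishes on $n-1$ independent marks is bounded by $Q$ on all marks in $\sigma_0$.

\smallskip\noindent\emph{The function.}
Number the steps $1,\dots,J$. Let $\phi_j$ be linear on the cones present after step $j$, with value $-1$ at the marks chosen in that step and $0$ on the other rays. On a maximal cone that step $j$ subdivides at $v$,
\[
\phi_j(w)=\max_F\big(-\nu_F(w)/\nu_F(v)\big).
\]
Here $F$ runs over the facets not containing $v$, and $\nu_F$ is the primitive inner normal. In particular, $\phi_j$ is strictly convex for the subdivision of that cone. Set
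\[
\Lambda=4n^2,\quad M=8\Lambda^2,\quad M_0=10Q^3M^J,\qquad
\Phi_0=\sum_{j\le n}M_0^{\,n+1-j}\phi_j+\sum_{j>n}M^{J-j}\phi_j .
\]
The values of $\Phi_0$ at the marks are moderate.

Let $\gamma,\gamma'\in\Sigma$ be maximal cones that share a facet and lie in one cone $\sigma_0\in\Sigma_0$. Let $v'$ be the mark of $\gamma'$ outside $\gamma$. Let $\nu$ be the linear form on $\spn\sigma_0$ that vanishes on the common facet and has $\nu(v')=1$. It is primitive, because $\gamma'$ is unimodular. Write $\phi^\gamma$ for the linear extension of $\phi|_\gamma$, and define the \emph{bend} $\beta(\phi)$ by
\[
\phi^{\gamma'}-\phi^\gamma=\beta(\phi)\,\nu .
\]
A function is strictly convex on the convex cone $\sigma_0$ if all these bends are positive. Let $i$ be the first step that separates $\gamma$ from $\gamma'$. Then $\beta(\phi_j)=0$ for $j<i$, and $\beta(\phi_i)>0$.

Suppose that $i\le n$. Each $\beta(\phi_j)$ is a difference of two fractions with numerators and denominators bounded by $Q$. So $\beta(\phi_i)\ge Q^{-2}$ and $|\beta(\phi_j)|\le2Q$. This gives
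\[
\beta(\Phi_0)\ge M_0^{\,n-i}\big(M_0Q^{-2}-4Q-4QM^J\big)\ge1 .
\]

Suppose that $i>n$. For a simplicial maximal cone $\sigma$, let $\|\cdot\|_\sigma$ be the largest absolute value of a linear form on the marks of $\sigma$. If $\sigma'$ arises from $\sigma$ in one step, then \eqref{eq:lambda} gives $\|\cdot\|_\sigma\le\Lambda\|\cdot\|_{\sigma'}$. Let $\sigma$ be the cone containing $\gamma$ and $\gamma'$ just before step $i$. For $j>i$, the form $\phi_j^\gamma$ has norm $1$ for the cone containing $\gamma$ after step $j$, and likewise for $\gamma'$. Hence
\[
|\beta(\phi_j)|\,\|\nu\|_\sigma\le2\Lambda^{j-i+1}.
\]
In the basis of marks of $\sigma$, the form $\phi_i^{\gamma'}-\phi_i^\gamma$ equals $w_l/\lambda_l-w_{l'}/\lambda_{l'}$ for some $l\ne l'$. So $\beta(\phi_i)\|\nu\|_\sigma\ge1$, and
\[
\beta(\Phi_0)\|\nu\|_\sigma\ge M^{J-i}\Big(1-2\Lambda\sum_{m\ge1}(\Lambda/M)^m\Big)\ge\frac12 .
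\]

In both cases $\beta(\Phi_0)\ge1/(2Q)$. Define $\Phi$ by rounding the values of $4nQ^2\Phi_0$ at the marks of $\Sigma$ to the nearest integers. The coordinates of $v'$ in the basis of marks of $\gamma$ are bounded by $Q$. So rounding changes a bend by at most $(1+nQ)/2<2nQ$, and all bends stay positive.
\end{proof}

\begin{lemma}\label{lem:embed}
There is a finite set $\mathcal M\subseteq\Z^N$ of moderate vectors whose characters define a locally closed embedding of $X_\Sigma$ in a projective space.
\end{lemma}

\begin{proof}
Let $\gamma\in\Sigma$ be maximal, and let $G$ be the $n\times N$ matrix whose rows are its generators. By unimodularity, $G$ maps $\Z^N$ onto $\Z^n$. Choose a nonzero maximal minor $q$, in columns $I$. For each $l\notin I$, Cramer's rule gives a moderate integer kernel vector supported on $I\cup\{l\}$ with $l$-th entry $q$. Modulo these vectors, any $a\in\Z^N$ can be reduced so that $|a_l|<|q|$ for $l\notin I$. If $Ga$ is moderate, then the reduced vector is moderate, again by Cramer's rule.

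Apply this to a basis of $\ker G\cap\Z^N$ and to preimages of the unit vectors. Together with the kernel vectors above, and taking both signs for vectors in the kernel, we obtain a set $\Gamma_\gamma\ni0$ of moderate generators of the semigroup $\gamma^\vee\cap\Z^N$. In the same way, we obtain a moderate $a_\gamma\in\Z^N$ with $\langle a_\gamma,\cdot\rangle=\Phi$ on $\gamma$.

Let $\psi(w)=\sum_{a\in\cA}|\langle a,w\rangle|$. For the cell $\sigma_0\in\Sigma_0$ containing $\gamma$, put $c_\gamma=\sum_{a\in\cA}e_aa$, where $e_a\in\{0,\pm1\}$ is the sign of $a$ on the relative interior of $\sigma_0$. Then $\psi-\langle c_\gamma,\cdot\rangle$ vanishes on $\sigma_0$ and is at least $1$ at every lattice point outside $\sigma_0$. Set
\[
\Psi=M_1\psi+\Phi,\qquad b_\gamma=M_1c_\gamma+a_\gamma .
\]
For a sufficiently large moderate integer $M_1$, every ray generator $v$ of $\Sigma$ satisfies
\[
\Psi(v)-\langle b_\gamma,v\rangle=0\ \text{ if }v\in\gamma,\qquad
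\Psi(v)-\langle b_\gamma,v\rangle\ge1\ \text{ if }v\notin\gamma .
\]
For $v\in\sigma_0$ this follows from Lemma~\ref{lem:subdiv} and integrality. For the other $v$ it follows from the size of $M_1$.

Choose a moderate integer $M_2$ larger than all $|\langle g,v\rangle|$, where $g\in\bigcup_\gamma\Gamma_\gamma$ and $v$ is a ray generator. Put $m_\gamma=-M_2b_\gamma$ and $\mathcal M=\bigcup_\gamma(m_\gamma+\Gamma_\gamma)$. Then $\langle m,v\rangle\ge-M_2\Psi(v)$ for all $m\in\mathcal M$. For $m=m_\gamma$, equality holds exactly when $v\in\gamma$.

So $\mathcal M$ defines a morphism on $X_\Sigma$, and $X_\gamma$ is the preimage of the affine chart where the coordinate $m_\gamma$ is nonzero. Over this chart the morphism is a closed embedding, because $\mathcal M-m_\gamma\supseteq\Gamma_\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Y$ be the closure of $U_f$ in $X_\Sigma$. By Theorem~\ref{thm:schon} and Proposition~\ref{prop:smooth}, it is complete and smooth, with SNC boundary. By Lemma~\ref{lem:embed}, the Laurent monomials $f^m$, $m\in\mathcal M$, embed it in some $\PP^\ell$. Clearing denominators and homogenizing gives forms $h_0,\dots,h_\ell$ of a moderate common degree $D$.

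Each $a\in\cA$ is non-negative or non-positive on each cone $\gamma\in\Sigma$. So if $a-b\in\cA$, one of $f^a$ and $f^b$ is a regular multiple of the other on $Y\cap X_\gamma$. In particular, one of $x_0=1,x_1,\dots,x_n$, say $x_j$, divides all the others there. Hence $U_f\subseteq\PP^n$ extends to a morphism $\pi:Y\to\PP^n$.

On the same chart, the ideal $(g_1,\dots,g_s)$ is generated by the $g_i/x_j^{d_i}$, where $d_i$ is the degree of the form $g_i$. The exponent of a quotient of two of these has at most $3\le n+1$ nonzero entries, each bounded by $H$. So one generator divides all the others, which proves~(iii).

The map $Y\to\PP^n\times\PP^\ell$ is a closed embedding onto the closure of the graph of~\eqref{eq:form}. That closure is the blow-up of $(h_0,\dots,h_\ell)$, which proves~(i). Finally, the inclusion $U_f\subseteq\pi^{-1}(U_f)$ is a section of $\pi$, so its image is closed in $\pi^{-1}(U_f)$. It is also dense. Thus $\pi^{-1}(U_f)=U_f$, which proves~(ii).
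\end{proof}

\subsection{Proof of the complexity bound (Theorem~\ref{thm:alg})}\label{sec:pfalg}

We use two standard facts about a fixed number of real variables~\cite{BPR}. First-order sentences can be decided in time polynomial in their length, the degrees and the bit size. Also, a family of polynomials has a number of realizable sign conditions that is polynomial in its cardinality and degrees.

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
For fixed $n$, moderate numbers are polynomial in $\delta$. The completed list takes $n$ rounds of derivatives, squarefree parts and resultants, so it is computed in polynomial time.

To find $\Sigma_0$, let $\mathcal T_j$ be the set of $w\in\Z^j$ with $\|w\|_\infty\le nV$ that lie in the projection of $\Trop(f)$ to the first $j$ coordinates. A point $w\in\Z^j$ lies in this projection if and only if
\[
\exists\,\kappa>0\ \ \forall\,\epsilon\in(0,\kappa)\ \ \exists\,z\in U_f(\C):\qquad
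\kappa\,\epsilon^{2w_l}\le|f_l(z)|^2\le\kappa^{-1}\epsilon^{2w_l}\quad(l\le j).
\]
Indeed, if $w$ is in the projection, it lifts to a rational point of $\Trop(f)$. By Theorem~\ref{thm:trop}, that point is attained by algebraic, hence convergent, Puiseux series. Conversely, a semialgebraic choice of $z$ as a function of $\epsilon$ has a Puiseux expansion with the required orders. The sentence has $2n+2$ real variables, so membership in $\mathcal T_j$ is decided in polynomial time.

For small $\epsilon$, distinct elements of $\mathcal T_j$ give distinct sign conditions on the functions $|f_l(z)|^2-\epsilon^{2i+1}$, $|i|\le nV$. So $|\mathcal T_j|$ is polynomial. We obtain $\mathcal T_{j+1}$ by testing the $2nV+1$ extensions of each element of $\mathcal T_j$. By Lemma~\ref{lem:fan}, $\mathcal T_N$ contains the ray generators of $\Sigma_0$ and a relative interior point of each of its cones. The signs of $\cA$ at these points give the cones and their incidences.

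The first sweep produces polynomially many cones. Each of the $O(\log\delta)$ later steps multiplies the number of maximal cones by at most $n$. Each group $G_\tau$ has order at most $\mu$ and can be listed by integer linear algebra, so $v_\tau$ is found by search. The remaining constructions in Lemmas~\ref{lem:subdiv} and~\ref{lem:embed} are integer linear algebra of polynomial size. They give polynomially many exponents of polynomial magnitude, and the forms $h_i$ can be expanded in polynomial time.
\end{proof}

\subsection{The case of real polynomials}

Let $k=\R$. A SOMS is a polynomial $\sum_a\lambda_ay^{2a}$ with all $\lambda_a\ge0$. The certificates of~\cite{RVZ} evaluate SOMS at a redundant list, and apply to strictly positive polynomials on compact sets. With the completed list and a denominator, one can certify global non-negativity.

We use the theorem of Einsiedler and Tuncel~\cite{ET}: an ideal of $\R[y_1^{\pm1},\dots,y_N^{\pm1}]$ contains a nonzero polynomial with non-negative coefficients if none of its initial ideals has a zero in the positive orthant. The weight $w=0$ is included, and integer weights give all initial ideals.

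\begin{proposition}[SOMS form of Artin's theorem]\label{prop:soms}
Let $g\in\R[x]$ be nonconstant and non-negative on $\R^n$, and let $f$ be its completed list. Then there are nonzero SOMS $\alpha$ and $\beta$ with $\alpha(f)\,g=\beta(f)$.
\end{proposition}

\begin{proof}
Say $f_1=g$, and fix $e\in\{\pm1\}^N$ with $e_1=-1$. The open orthant with signs $e$ contains no point of $U_f$.

For $w\in\Z^N$, consider the closure of $\{(\epsilon,\epsilon^{-w}f(x)):\epsilon\ne0,\ x\in U_f\}$ in $\mathbb A^1\times T$. It is flat over $\mathbb A^1$, and its fiber over $0$ is defined by the initial ideal of $U_f$ for the weight $w$. Each complex point of this fiber is the limit of a formal curve with $\epsilon\ne0$. The curve gives an arc $z$ over a finite extension $\C((\epsilon_1))$, and the local ring of the fiber at the point is $R_z/\epsilon_1R_z$. By Theorem~\ref{thm:schon}, the fiber is smooth.

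A real point of the fiber in the orthant $e$ would therefore move to a real point with $\epsilon>0$ in the same orthant, which is impossible. By~\cite{ET}, there is a nonzero polynomial $F_e$ with non-negative coefficients such that $F_e(e_1f_1,\dots,e_Nf_N)=0$.

We now split by the parity of exponents, as in~\cite{RVZ}. Two such relations whose signs differ only in $e_N$ read
\[
A+f_NB=0,\qquad A'-f_NB'=0,
\]
where $A,B,A',B'$ are polynomials with non-negative coefficients in $e_1f_1,\dots,e_{N-1}f_{N-1}$ and $f_N^2$. They imply
\[
AA'+f_N^2BB'+AB'+A'B=0 .
\]
This is a nontrivial relation with non-negative coefficients in which $f_N$ has only even exponents. Repeating the argument for $f_{N-1},\dots,f_2$ leaves a relation $\beta(f)-g\,\alpha(f)=0$, with SOMS $\alpha,\beta$ that are not both zero. A nonzero SOMS is positive on $U_f(\R)$, so both are nonzero.
\end{proof}

\section{Conclusions and future work}\label{sec:end}

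Once derivatives and iterated discriminants are added to a list of polynomials, one blow-up of monomials in the list resolves it. This gives log resolutions, and resolutions of projective varieties, of degree polynomial in the input degree and doubly exponential in the dimension. It also gives a polynomial-time algorithm in fixed dimension, and the explicit threshold $p>\delta^{4^n}$ for resolution in positive characteristic.

Three questions remain. First, we do not know whether similar bounds hold for resolutions that are isomorphisms over the whole regular locus (Remark~\ref{rem:weak}). Second, the doubly exponential growth enters only through Definition~\ref{def:list}, since the toric part costs just a power $n^{O(1)}$. A sch\"on list of singly exponential size and degree would therefore give a singly exponential resolution. Third, beyond separability of the $P_j$, the characteristic is used only in Abhyankar's lemma and in the integration in Lemma~\ref{lem:thom}. It would be interesting to know which redundant polynomials could replace the derivatives when the ramification is wild.

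\end{document}
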